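\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pd}{\check{\mathbb P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\overline{\mathcal P}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\Rad}{\operatorname{Rad}}

\begin{document}

\title{Lefschetz Theorems for Perverse Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

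\begin{abstract}
We show that the category of perverse sheaves on a projective manifold with
characteristic variety in a given Lagrangian $\Lambda$ is equivalent to a
category of perverse sheaves on the projective plane. This gives a quiver
description whose relations are read off from the braid monodromy of one
curve. We also compute the stalks of the stack of microlocal perverse sheaves
at arbitrary singularities of $\Lambda$, and prove Hartogs and Lefschetz
theorems for this stack.
\end{abstract}
\maketitle
\tableofcontents

In \cite{B} Braden found a quiver description of the category
$\cP_\Lambda(X)$ of perverse sheaves with characteristic variety in $\Lambda$,
for $X$ a Grassmannian of type A or D and $\Lambda$ the conormal variety of the
Schubert cells. He glued local models along the singularities of $\Lambda$ of
codimension one and two. This was possible because those singularities are
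normal crossings and a Borel group has finitely many orbits on $\Lambda$; as
he explains, the full flag variety is already out of reach. For general
$\Lambda$, Gelfand, MacPherson and Vilonen \cite{GMV1} proved that the category
can in principle be described by a finitely presented algebra. In \cite{GMV2}
they found the local models in codimensions zero and one, and left
codimension two open. Kashiwara and Vilonen \cite{KV} then proved Kashiwara's
conjecture that, over $\C$, no conditions arise in codimension three or more.

Here we compute $\cP_\Lambda(X)$ for every projective manifold $X$, every
$\Lambda$ and every coefficient field, in terms of one plane curve. Take a
generic net $\Pi\cong\PP^2$ of cubic hypersurfaces, and let $C\subset\Pi$ be
the curve of those with a conormal vector in $\Lambda$. We prove that
$\cP_\Lambda(X)$ is equivalent to the category of perverse sheaves on $\Pi$
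with characteristic variety in $T^*_\Pi\Pi\cup T^*_C\Pi$, taken modulo
constant sheaves (Theorem \ref{plane}). Thus every such category already
occurs in dimension two. A quiver description follows, with Morse groups at
the vertices and relations given by a uniform formula in the braids of $C$
(Theorem \ref{quiver}). It requires no knowledge of the codimension two
singularities of $\Lambda$.

We prove two further results, about the stack $\cE$ of microlocal perverse
sheaves. The first is a local version of the same computation. It describes the
stalk of $\cE$ at any point, including the codimension two points not treated
in \cite{GMV2} (Theorem \ref{stalk}). The second is a global strengthening of
Kashiwara's conjecture. In dimension at least three, objects of $\cE$ extend
uniquely across any Stein compact set, such as a closed ball. On a projective
Legendrian they extend uniquely from a neighborhood of a single generic
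surface (Theorem \ref{hartogs}). The proof uses the theorem of \cite{KV} as its
local input.

The description is uniform but not small. The curve $C$ has large degree, and
we do not compute its braid monodromy in closed form for flag varieties.

Several ingredients come from earlier work. The Radon transform is
Brylinski's \cite{Br}, and Beilinson \cite{Be} combines it with a Veronese
embedding to study singular supports. The underlying quiver, and the use of
families of disks modulo constant sheaves, are from \cite{GMV1,GMV2}. The
criterion in \S\ref{foxsec} is a form of the variation criterion of \cite{MV}.
Braids acting on parabolic cocycles are used in \cite{ADR} to compute Radon
transforms on the plane. Proposition \ref{morse} is a version for stacks of
the theorems of Goresky--MacPherson \cite{GM} and Hamm--L\^e \cite{HL2} on
homotopical depth; see \cite{R} for results of this kind in the \'etale
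topology.

The results are stated in \S1. In \S2 we establish the two properties of
discriminants that we need. \S3 contains the local calculations with Morse
groups and the Morse theory of stacks, and \S4 assembles the proofs.

\section{Preliminaries and statement of results}

\subsection{Conventions}
Sheaves have coefficients in a field $k$. It is arbitrary, except that
$k=\C$ whenever the stack $\cE$ appears. For a closed subvariety $Z$ of a
complex manifold $W$, let $T^*_ZW$ be the closure of the conormal bundle to
the smooth part of $Z$. For a closed conic Lagrangian $\Lambda\subset T^*W$,
the perverse sheaves $F$ with $SS(F)\subset\Lambda$ form a Serre subcategory
$\cP_\Lambda(W)$.

If $D\subset W$ is a hypersurface, we write $\cP_D(W)$ for $\cP_\Lambda(W)$
with $\Lambda=T^*_WW\cup T^*_DW$. The conormal varieties of the singular strata
of $D$ are {\em not} included. If $W$ is simply connected, $\bP_D(W)$ denotes
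the quotient of $\cP_D(W)$ by the Serre subcategory of constant perverse
sheaves.

We use the following facts freely \cite{GM,KS}. If $F$ is perverse and
constructible for a Whitney stratification, then $SS(F)$ is the union of the
conormal varieties of the strata at which the Morse group of $F$ is nonzero.
Morse groups are exact functors. Restriction to a transverse submanifold,
suitably shifted, preserves perversity, Morse groups and intermediate
extensions.

\subsection{The main result}\label{mainsec}
Let $X\subset\PP^r$ be a connected projective manifold, and let
$\Lambda=\bigcup_aT^*_{Z_a}X$ for finitely many distinct irreducible
subvarieties $Z_a$. We assume that no $Z_a$ is a point. This loses nothing:
since $\PP^1$ is simply connected, pullback identifies $\cP_\Lambda(X)$ with
the corresponding category for $Z_a\times\PP^1\subset X\times\PP^1$.

Let $\Pd$ be the projective space of cubic forms on $\PP^r$. Let
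$D_a\subset\Pd$ be the closure of the set of cubics tangent to $Z_a$ at a
smooth point, and put $D=\bigcup D_a$. We will see that each $D_a$ is a
hypersurface. Choose a generic plane $\Pi\subset\Pd$, and call $C=D\cap\Pi$ the
{\em discriminant curve}.

\begin{thm}\label{plane}
The Radon transform followed by restriction to $\Pi$ is an equivalence of
categories
\[\cP_\Lambda(X)\longrightarrow\bP_C(\Pi).\]
\end{thm}

\subsection{The quiver category}\label{quivsec}
We recall the braid monodromy of $C$; see \cite{CS}. Project from a generic
point $o\in\Pi\setminus C$, and fix a generic line $\ell$ through $o$. The group
$\Phi=\pi_1(\ell\setminus(C\cup\{o\}))$ is free on meridians $x_1,\dots,x_d$,
where $d=\deg C$ and $x_1\cdots x_d$ encircles all of $\ell\cap C$.

Each critical point $c$ of the projection of $C$ is a simple tangency or a
singular point. A small disk near $c$ in a neighboring line meets $C$ in $\nu$
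points, with meridians $y_1,\dots,y_\nu$. Moving the disk once around $c$ gives
a braid $\beta_c$, which acts on the free group on the $y_j$. A path of lines
back to $\ell$ turns the $y_j$ into elements of $\Phi$. By the Zariski--van
Kampen theorem, $G=\pi_1(\Pi\setminus C)$ is the quotient of $\Phi$ by the
relations $x_1\cdots x_d=1$ and $\beta_c(y_i)=y_i$.

Let $R\subset k\Phi$ be the finite set consisting of
\begin{itemize}
\item the element $x_1\cdots x_d-1$,
\item the element $y_1-y_2$ for each simple tangency, and
\item for each singular point $c$ and $1\le i,j\le\nu$, the element
\begin{equation}\label{fox}
\Bigl(\frac{\partial\beta_c(y_i)}{\partial y_j}-\delta_{ij}\Bigr)(y_j-1),
\end{equation}
where $\partial/\partial y_j$ is the Fox derivative.
\end{itemize}
Every component of $C$ has an ordinary cusp (Lemma \ref{cusp}). So for each $i$
we can choose a cusp and $g\in\Phi$ with $x_i=gy_1g^{-1}$ in $G$. Put
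$z_i=gy_2g^{-1}$.

\begin{defn}
An object of $\cA(C)$ consists of finite dimensional vector spaces
$M_1,\dots,M_d$ and maps $m_{ij}\colon M_j\to M_i$ for all $i,j$. Write
$M=\bigoplus M_i$ and $m=\sum m_{ij}$, and let $e_i$ be the projection onto
$M_i$. We require:
\begin{enumerate}
\item Each $1+m_{ii}$ is invertible, so that $\Phi$ acts on $M$ by
$x_i=1+e_im$.
\item $m\rho=0$ for every $\rho\in R$.
\item $e_imz_ie_i=-e_i$ for every $i$.
\end{enumerate}
Morphisms are families of maps $M_i\to M'_i$ commuting with the $m_{ij}$.
\end{defn}

\begin{thm}\label{quiver}
There is an equivalence $\cP_\Lambda(X)\cong\cA(C)$. Under it, $M_i$ is the
Morse group at the point of $\Lambda$ determined by the $i$th cubic of
$\ell\cap C$.
\end{thm}

At a node, the vanishing of the elements (\ref{fox}) says that
$(y_2-1)(y_1-1)=0$. At a cusp it says that
\begin{equation}\label{cusprel}
(y_1-1)\,y_2\,(y_1-1)=-(y_1-1).
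\end{equation}
In both cases the relation with the indices exchanged is also imposed. These
are the classical relations for two vanishing cycles which are disjoint, or
which meet once. In this sense Theorem \ref{quiver} is a converse to
Picard--Lefschetz theory.

\begin{cor}
The category $\cP_\Lambda(X)$ depends only on the braid monodromy of $C$. In
particular it is constant in any connected family of pairs $(X,\Lambda)$ whose
discriminant curves form an equisingular family.
\end{cor}

\subsection{Stalks of the microlocal stack}\label{stalksec}
Now let $X$ be any complex manifold, and let $L$ be a closed Legendrian
subvariety of an open subset of the projectivized cotangent bundle $P^*X$.
Microlocal perverse sheaves supported on $L$, or equivalently regular holonomic
microdifferential modules, form a stack $\cE$ on $L$ \cite{GMV2,W}. Points of
the zero section of $T^*X$ are reduced to this setting by adding a variable.

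Take $p\in L$. After a contact transformation we may assume that $X=B\times\C$
for a small ball $B$, that $p$ is the only point of $L$ over the origin, and
that $p=dt$, where $t$ is the coordinate on $\C$ (\cite{KK}, Corollary 1.6.4).
Then $L$ is the conormal variety of a hypersurface $D$ which is finite over
$B$, say of degree $d$. Let $\Sigma\subset B$ be the branch locus. Let $\Gamma$
be the image of $\pi_1(B\setminus\Sigma)$ in the braid group on $d$ strands.

\begin{defn}
A {\em Picard--Lefschetz system} is a finite dimensional vector space $V$ with
a decomposition $V=M_1\oplus\dots\oplus M_d$ and automorphisms $x_1,\dots,x_d$
such that $(x_i-1)V\subset M_i$. The braid group acts on the set of such
structures on $V$: its $i$th generator replaces the pairs $(M_i,x_i)$ and
$(M_{i+1},x_{i+1})$ by
\[(x_iM_{i+1},\;x_ix_{i+1}x_i^{-1})\quad\text{and}\quad(M_i,\;x_i).\]
Morphisms are linear maps respecting the $M_i$ and the $x_i$.
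\end{defn}

\begin{thm}\label{stalk}
The stalk $\cE_p$ is equivalent to the category of Picard--Lefschetz systems
fixed by $\Gamma$.
\end{thm}

For example, take the cusp $t^2=b^3$. Here $\Gamma$ is generated by the cube of
the elementary braid. A system is fixed when $x_1x_2M_1=M_2$ and
$x_2x_1M_2=M_1$, and it is then determined by the vector space $M_1$ with its
automorphism $x_1$. This is the expected answer at a smooth point of $L$.

\subsection{Extension theorems}
For a compact set $Y\subset L$, let $\cE(Y)$ be the category of germs of objects
along $Y$. Call a compact set {\em Stein} if it has a fundamental system of
Stein open neighborhoods in $L$.

\begin{thm}\label{hartogs}
Suppose that $\dim L\ge3$.
\begin{enumerate}
\item[(a)] For every Stein compact set $K\subset L$, the restriction
$\cE(L)\to\cE(L\setminus K)$ is an equivalence.
\item[(b)] If $L$ is projective and $Y$ is a generic linear section of $L$ of
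dimension two, the restriction $\cE(L)\to\cE(Y)$ is an equivalence.
\end{enumerate}
\end{thm}

For smooth $L$ the objects of $\cE$ are twisted local systems. This case shows
that the surface in (b) cannot be replaced by a curve. The same proof gives a
hyperplane theorem for ordinary perverse sheaves, over any field.

\begin{thm}\label{hyperplane}
Let $X$ and $\Lambda$ be as in \S\ref{mainsec}. Suppose that every $Z_a$ has
dimension at least three, and that every fiber of $\Lambda\to X$ has dimension at
most $\dim X-2$. Let $Y$ be a generic hyperplane section, and put
$\Lambda_Y=\bigcup T^*_{Z_a\cap Y}Y$. Then restriction gives an equivalence
$\cP_\Lambda(X)\cong\cP_{\Lambda_Y}(Y)$.
\end{thm}

\section{Conormal geometry of the discriminant}

We keep the notation of \S\ref{mainsec}, and put $N=\dim\Pd$. The Veronese map
embeds $\PP^r$ in the space $\PP$ dual to $\Pd$, with codimension at least two.
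The projectivized conormal variety of $Z_a$ in $\PP$ is
\[L_a=\{(x,h)\in Z_a\times\Pd\mid h(x)=0,\ dh(x)\in T^*_{Z_a}\PP^r\}.\]
It is irreducible of dimension $N-1$, and membership in it depends only on the
$1$-jet of $h$ at $x$. Let $q\colon L=\bigcup L_a\to\Pd$ be the projection, so
that $q(L_a)=D_a$.

\subsection{Fibers of positive dimension}
Fix a Whitney stratification of $\PP^r$ in which each $Z_a$ is a union of
strata. A cubic has an arbitrary $3$-jet at a given point $x$, and the cubics
with zero $2$-jet at $x$ have no other common zero. By Bertini's theorem, a
general cubic $h$ with a prescribed $2$-jet at $x$ is therefore transverse to
all strata away from $x$. By Whitney's condition (a), for such $h$ we have
\begin{equation}\label{bertini}
q^{-1}(h)\subset\{(x,h)\}.
\end{equation}

\begin{lemma}\label{small}
The points of $L_a$ which are not isolated in their fiber over $\Pd$ form a
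subset of codimension at least two.
\end{lemma}
\begin{proof}
Fix $x$ and a $1$-jet at $x$ which occurs in $L_a$, and consider the cubics
with this $1$-jet. By (\ref{bertini}), those for which $(x,h)$ is not isolated
have codimension at least one. This suffices over the singular locus of $Z_a$,
since the part of $L_a$ lying over it already has codimension at least one.

If $x$ is a smooth point of $Z_a$, the quadratic and cubic terms of $h|_{Z_a}$
are arbitrary. Outside a set of codimension two, $x$ is then a critical point
of type $A_1$ or $A_2$, and so it is isolated.
\end{proof}

It follows that $D_a$ is a hypersurface. By biduality, $L_a$ is also its
projectivized conormal variety. Since $q$ contracts no divisor, we also obtain:

\begin{cor}\label{codim}
If $Y\subset\Pd$ has codimension at least three, the part of
$T^*_{\Pd}\Pd\cup T^*_D\Pd$ lying over $Y$ has codimension at least two in it.
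\end{cor}

\subsection{Cusps}

\begin{lemma}\label{cusp}
Every irreducible component of $C$ contains an ordinary cusp of $C$.
\end{lemma}
\begin{proof}
By Bertini's theorem the components are the curves $D_a\cap\Pi$. Take a smooth
point $x\in Z_a$ and a $1$-jet at $x$ which occurs in $L_a$ and in no other
$L_b$. Since $\dim Z_a>0$, we can extend it to a $2$-jet whose Hessian on $Z_a$
has corank one. A general $h$ with this $2$-jet satisfies (\ref{bertini}), and
$h|_{Z_a}$ has type $A_2$ at $x$.

The pairs $(x,h)$ with these properties form a nonempty open subset of the
divisor in $L_a$ where the Hessian degenerates, and $q$ is injective on it. Its
image has dimension $N-2$, so it meets $\Pi$. Near such an $h$ the cubics give a
versal unfolding of the $A_2$ singularity. Hence $D$ is locally the product of
a cusp with $\C^{N-2}$, and the transverse plane $\Pi$ cuts out a cusp.
\end{proof}

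\section{Morse groups and stacks}

\subsection{Purity}
Over $\C$ the following lemma can be deduced from the full faithfulness of
restriction in codimension two (\cite{KK}, Theorem 1.2.2). We give a direct
proof for any field.

\begin{lemma}\label{purity}
Let $\Lambda\subset T^*W$ be a closed conic Lagrangian. Let $Y\subset W$ be a
closed analytic subset such that the part of $\Lambda$ over $Y$ has codimension
at least two in $\Lambda$. Suppose that a perverse sheaf $F$ has no nonzero
subobject supported on $Y$, and that $SS(F)\subset\Lambda$ over $W\setminus Y$.
Then $SS(F)\subset\Lambda$.
\end{lemma}
\begin{proof}
Choose a Whitney stratification adapted to $F$, $\Lambda$ and $Y$. If the lemma
fails, take a stratum $S\subset Y$ of largest dimension with a nonzero Morse
group. Restrict to a normal slice $(\C^n,0)$ at a general point of $S$. We
obtain a perverse sheaf $F'$ with no subobject supported at $0$, so
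$H^0_{\{0\}}(F')=0$. The components of $SS(F')$ other than $U=T^*_0\C^n$ come
from $\Lambda$. By hypothesis they meet $U$ in a cone $E$ of dimension at most
$n-2$.

The shifted microlocalization $P=\mu_0(F')[n]$ is a perverse sheaf on $U$. It
satisfies $H^{-n}(U,P)=H^0_{\{0\}}(F')$, and on $U\setminus E$ it is a local
system in degree $-n$ whose stalk is the Morse group (\cite{KS}, \S\S4.3, 6.4
and 10.3). As $U\setminus E$ is simply connected, the Morse group equals
$H^{-n}(U\setminus E,P)$. Perversity gives $H^i_E(U,P)=0$ for $i<-\dim E$, and
so for $i\le1-n$. Thus the Morse group equals $H^{-n}(U,P)=0$, a contradiction.
\end{proof}

\subsection{Singular points of plane curves}\label{foxsec}
Let $c$ be a singular point of a plane curve $C$, and let $V$ be a local system
on the complement of $C$ in a small ball $U$ around $c$. Define $y_j$ and
$\beta_c$ as in \S\ref{quivsec}.

\begin{lemma}\label{foxlemma}
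The Morse group of $\IC(V)$ at $c$ vanishes if and only if the elements
{\rm(\ref{fox})} act by zero on $V$. At an ordinary cusp this implies
{\rm(\ref{cusprel})}.
\end{lemma}
\begin{proof}
Let $\Delta$ be the disk used to define the $y_j$. It is a complex link of $c$.
Away from $c$ we have $\IC(V)=j_*V[2]$, where $j$ is the inclusion of
$U\setminus C$ and $j_*$ is not derived. The stalk of $\IC(V)$ at $c$ is
$H^1(U\setminus\{c\},j_*V)$ in degree $-1$ and is zero in degree $0$. So the
Morse group is the cokernel of
\begin{equation}\label{res}
H^1(U\setminus\{c\},j_*V)\longrightarrow H^1(\Delta,j_*V).
\end{equation}

Let $\Phi_c=\pi_1(\Delta\setminus C)$ be the free group on the $y_j$. Then
$G_c=\pi_1(U\setminus C)$ is its quotient by the relations $\beta_c(y_i)=y_i$.
By the Leray spectral sequence for $j$, the two sides of (\ref{res}) consist of
the classes in $H^1(G_c,V)$ and $H^1(\Phi_c,V)$ which restrict to zero on every
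meridian. On $\Phi_c$ these are represented by the cocycles $u$ with
\[u(y_j)=(y_j-1)v_j,\qquad v_1,\dots,v_\nu\in V\text{ arbitrary}.\]
Coboundaries descend to $G_c$. Hence (\ref{res}) is onto exactly when every such
$u$ descends to $G_c$, that is, when $u(\beta_c(y_i))=u(y_i)$ for all $i$. Since
$u(w)=\sum_j(\partial w/\partial y_j)\,u(y_j)$, this is the first assertion.

At a cusp, $y_1y_2y_1=y_2y_1y_2$ in $G_c$. Evaluating $u$ on both sides with
$v_2=0$ gives $(1+y_1y_2-y_2)(y_1-1)v_1=0$, which is (\ref{cusprel}).
\end{proof}

\subsection{Morse theory for stacks}
Let $\cS$ be a stack of categories on a Hausdorff space. For a subspace $A$,
write $\cS(A)$ for the sections of the pullback of $\cS$ to $A$. If $A$ is
compact, this is the direct limit of the sections over neighborhoods of $A$. If
$A$ and $A'$ are closed, then
\begin{equation}\label{mv}
\cS(A\cup A')\cong\cS(A)\times_{\cS(A\cap A')}\cS(A'),
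\end{equation}
as one checks on stalks. All limits of categories are $2$-limits.

A stack on a stratified space is {\em constructible} if it is locally constant
on each stratum. Such stacks are invariant under stratum-preserving homotopies
(\cite{T}, \S3). In particular, a stratum-preserving deformation retraction
induces an equivalence on sections.

\begin{defn}
A functor has {\em level $1$} if it is faithful, {\em level $2$} if it is fully
faithful, and {\em level $e$}, for any $e\ge3$, if it is an equivalence. Every
functor has level $e$ for $e\le0$. A pair $(A,A')$ has level $e$ if
$\cS(A)\to\cS(A')$ does.
\end{defn}

Functors of level $e$ are closed under composition, base change, limits and
filtered colimits. If $\cC\to\cB$ has level $e$, then the diagonal
$\cC\to\cC\times_\cB\cC$ has level $e+1$. Indeed, the diagonal is always
faithful. It is full if $\cC\to\cB$ is faithful, and essentially surjective if
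$\cC\to\cB$ is fully faithful. Now let $I=[0,1]$, and pull $\cS$ back from $A$ to
$A\times I$. By (\ref{mv}), restriction to $A\times\partial I\cup A'\times I$ is
the diagonal of $\cS(A)\to\cS(A')$. Therefore
\begin{equation}\label{susp}
\text{if $(A,A')$ has level $e$, then $(A,A')\times(I,\partial I)$ has level
$e+1$.}
\end{equation}

\begin{defn}
A constructible stack on a Whitney stratified complex space has {\em depth $e$}
if, for each stratum $S$, the pair $(\cN,\partial\cN)$ formed by a closed normal
slice and its link has level $e-\dim_\C S$.
\end{defn}

Restriction to a transverse section of codimension $s$ turns a stack of depth
$e$ into one of depth $e-s$, since the normal slices do not change.

\begin{prop}\label{morse}
Let $W$ be a compact Hausdorff space and $Y\subset W$ a closed subset. Suppose
that $W\setminus Y$ is a Whitney stratified closed analytic subset of some
$\C^n$. Let $\cS$ be a stack on $W$ which is constructible and has depth $e$ on
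$W\setminus Y$. Then $(W,Y)$ has level $e$.
\end{prop}
\begin{proof}
We use induction on $\dim(W\setminus Y)$. The homeomorphisms and retractions
quoted from \cite{GM} come from Thom's isotopy lemma, and preserve strata.

Let $S$ be a stratum of dimension $s$, with closed complex link
$\cL\subset\partial\cN$. We first claim that $(\cN,\cL)$ has level $e-s$. If
$\cL$ is empty then so is $\partial\cN$, and this is the hypothesis. Otherwise,
the interior of $\cL$ is a transverse section of codimension $s+1$. It is closed
in an open ball, so it embeds as a closed analytic subset of an affine space. By
induction $(\cL,\partial\cL)$ has level $e-s-1$.

Take $\cN$ in the cylindrical form of \cite{GM}, Part II, \S2. It is the part
of the slice which lies in a small ball and is mapped into a much smaller disk
by a generic linear function $f$. Over the boundary circle, $f$ is a bundle with
fiber $\cL$. On the boundary of the ball it is a trivial bundle over the whole
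disk, with fiber $\partial\cL$. Write $\partial\cN=A\cup A'$, where $A'$ is the
part over the lower semicircle, and $A$ is the union of the part over the upper
semicircle with the part in the boundary of the ball. Then $A$ deformation
retracts onto $\cL$, and
\[(A',A\cap A')\cong(\cL,\partial\cL)\times(I,\partial I).\]
By (\ref{susp}) and (\ref{mv}), the pair $(\partial\cN,\cL)$ has level $e-s$. So
does $(\cN,\partial\cN)$, and the claim follows.

Now let $\varphi$ be a proper Morse function on $W\setminus Y$, in the
stratified sense, which is a strictly plurisubharmonic perturbation of $|z|^2$.
The sets $W_v=Y\cup\{\varphi\ge v\}$ are a fundamental system of compact
neighborhoods of $Y$, and $W_v=W$ for $v\ll0$. So it suffices to show that each
pair $(W_v,W_{v'})$ with $v<v'$ regular values has level $e$.

Between critical values, $\cS(W_v)$ does not change. At a critical point on a
stratum of dimension $s$, the function $-\varphi$ has index $\lambda\ge s$ along
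the stratum. By the main theorem of stratified Morse theory (\cite{GM}, Part I,
\S3 and Part II, \S2), passing this point attaches, up to deformation retraction,
the pair
\[(\cN,\cL)\times(I,\partial I)^\lambda.\]
By the claim and (\ref{susp}), this pair has level $e-s+\lambda\ge e$. Now apply
(\ref{mv}).
\end{proof}

\subsection{The stack $\cE$}
We need two known results.
\begin{itemize}
\item[(E1)] Suppose that $p$ is the only point of $L$ over $x\in X$, and let $D$
be the image of $L$. Then microlocalization identifies $\cE_p$ with the category
of germs at $x$ of objects of $\cP_D$, modulo constant sheaves (\cite{W};
\cite{GMV2}, Lemma 2.5).
\item[(E2)] Let $U\subset L$ be open and $Z\subset U$ a closed analytic subset.
Then $\cE(U)\to\cE(U\setminus Z)$ is faithful, fully faithful or an equivalence
when $Z$ has codimension at least one, two or three respectively (\cite{KV},
\S1 and Theorem 1.1).
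\end{itemize}
We also note that for any $\Lambda$, the stack $U\mapsto\cP_\Lambda(U)$ on $X$ is
constructible for every Whitney stratification adapted to $\Lambda$. The stack of
all perverse sheaves constructible for the stratification has this property
\cite{T}, and the vanishing of the Morse groups along given strata can be tested
in any conical neighborhood.

\begin{prop}\label{Edepth}
There is a Whitney stratification of $L$ for which $\cE$ is constructible and
has depth $\dim L$.
\end{prop}
\begin{proof}
We first work locally. After a contact transformation the map $L\to X$ is finite.
Stratify it, so that every stratum of $L$ is a covering space of a stratum of
$X$. Take a point of a stratum $S$ lying over a stratum $S'$, and replace $L$ by
its germ at this point. Then $S$ is the whole preimage of $S'$ and maps
bijectively to it, and we may assume that $S'$ is contractible. The restriction of
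the stack $\cP_D$ to $S'$ is constant, say with fiber $\cC$. Microlocalization
gives a functor to $\cE(S)$ from the quotient of $\cC$ by the constant sheaves. By
(E1) it induces an equivalence with every stalk, so $\cE$ is constant on $S$.

To pass to a global stratification, let $Z\subset L$ be a closed analytic subset.
Let $Z'$ be the set of points near which the restriction of $\cE$ to $Z$ is not
locally constant. Refine one of the local stratifications so that $Z$ is a union
of strata. By local triviality and homotopy invariance, $Z'$ is a closed union of
strata, and it contains no stratum which is open in $Z$. So $Z'$ is analytic and
nowhere dense in $Z$. Iterate this starting from $Z=L$, and refine the resulting
filtration to a Whitney stratification.

Finally, if $U$ is a conical neighborhood of a point of a stratum $S$, then
$\cE(U)\cong\cE(\cN)$ and $\cE(U\setminus S)\cong\cE(\partial\cN)$. So the
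assertion about depth is (E2).
\end{proof}

\section{Proof of the main theorems}

\subsection{The Radon transform}
Let $Q\subset\PP\times\Pd$ be the incidence variety, with projections $p_1$ and
$p_2$. It is identified with both $P^*\PP$ and $P^*\Pd$. Put
$\Rad F=Rp_{2*}p_1^*F[N-1]$. Brylinski's theorem \cite{Br} says the following.
For perverse $F$, the perverse cohomology of $\Rad F$ is constant in nonzero
degrees. The functor ${}^pH^0\Rad$ is an equivalence between the categories of
perverse sheaves on $\PP$ and on $\Pd$, both taken modulo constant sheaves. It
preserves the projectivized characteristic variety as a subset of $Q$. The proof
does not depend on the coefficient field; compare \cite{Be}, \S1.6, and
\cite{LMW}.

\begin{prop}\label{radon}
The Radon transform is an equivalence $\cP_\Lambda(X)\to\bP_D(\Pd)$.
\end{prop}
\begin{proof}
Let $\Lambda'=T^*_\PP\PP\cup\bigcup T^*_{Z_a}\PP$. Brylinski's theorem identifies
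$\bP_D(\Pd)$ with the quotient of $\cP_{\Lambda'}(\PP)$ by the constant sheaves.
Since $X$ has codimension at least two, $\PP\setminus X$ is simply connected. So a
simple object of $\cP_{\Lambda'}(\PP)$ is either $k_\PP[N]$ or an object of
$\cP_\Lambda(X)$. For $F\in\cP_\Lambda(X)$ we have
$\operatorname{Ext}^1(k_\PP[N],F)=H^{1-N}(X,F)=0$, because $1-N<-\dim X$. By
duality, extensions in the other direction vanish too. Hence
$\cP_{\Lambda'}(\PP)$ is the direct sum of $\cP_\Lambda(X)$ and the category of
constant sheaves.
\end{proof}

\subsection{Cutting by a plane}
Fix a Whitney stratification of $\Pd$ adapted to $D$. The generic plane $\Pi$ is
transverse to it, and meets every stratum of codimension at most two.

\begin{lemma}\label{minimal}
Every object of $\cP_C(\Pi)$ is the intermediate extension of a local system on
$\Pi\setminus C$. The same holds for $\cP_D(\Pd)$ and $\Pd\setminus D$.
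\end{lemma}
\begin{proof}
Both categories are closed under subquotients. So it is enough to show that they
contain no simple object supported on $C$, respectively on $D$. A skyscraper sheaf
is not in $\cP_C(\Pi)$. Consider the intermediate extension of a local system of
rank $n>0$ on an open part of a component of $C$. At the cusp given by Lemma
\ref{cusp} its stalk has dimension at most $n$, while the complex link of $C$
consists of two points. The Morse group there has dimension at least $2n-n>0$, so
this sheaf is not in $\cP_C(\Pi)$ either.

Restriction to $\Pi$ preserves Morse groups, so it maps $\cP_D(\Pd)$ to
$\cP_C(\Pi)$. The support of a nonzero object of $\cP_D(\Pd)$ supported on $D$
would contain some $D_a$. Its restriction would then be nonzero and supported on
$C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By Proposition \ref{radon}, it suffices to show that restriction
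$\cP_D(\Pd)\to\cP_C(\Pi)$ is an equivalence. Zariski's theorem \cite{HL1} gives
$\pi_1(\Pi\setminus C)\cong\pi_1(\Pd\setminus D)$. Together with Lemma
\ref{minimal}, this shows that restriction is fully faithful.

Let $\IC(V)$ be an object of $\cP_C(\Pi)$. Extend $V$ to a local system on
$\Pd\setminus D$, and let $F$ be its intermediate extension. Then $F$ restricts to
$\IC(V)$. Every stratum of codimension two meets $\Pi$, so the Morse groups of $F$
at these strata vanish. Thus $F$ belongs to $\cP_D$ outside the union $Y$ of the
strata of codimension at least three. By Corollary \ref{codim}, Lemma \ref{purity}
applies to $Y$, and $F\in\cP_D(\Pd)$.
\end{proof}

\subsection{The quiver relations}

\begin{proof}[Proof of Theorem \ref{quiver}]
The sum of the elements (\ref{fox}) over $j$ is $\beta_c(y_i)-y_i$. So a
representation of $\Phi$ annihilated by $R$ factors through $G$. By Lemmas
\ref{minimal} and \ref{foxlemma}, $\cP_C(\Pi)$ is equivalent to the category of
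finite dimensional representations $V$ of $\Phi$ annihilated by $R$. The constant
sheaves correspond to the trivial representations.

When all objects have finite length, the quotient by a Serre subcategory is
equivalent to the full subcategory of objects having no nonzero subobject or
quotient in it. So by Theorem \ref{plane}, $\cP_\Lambda(X)$ is equivalent to the
category of those $V$ which have no invariants and no coinvariants.

Given such a $V$, put $M_i=(x_i-1)V$ and $m_{ij}=(x_i-1)|_{M_j}$. Let
$\sigma\colon M\to V$ be the sum map, and let $\tau\colon V\to M$ have components
$x_i-1$. Then $\sigma$ is onto, $\tau$ is injective, and $m=\tau\sigma$. Relation
(1) holds because $1+m_{ii}=x_i|_{M_i}$. We have $\sigma(1+e_im)=x_i\sigma$, so
$\sigma$ is $\Phi$-equivariant. Hence $m\rho=\tau\rho\sigma=0$ for $\rho\in R$,
which is relation (2). Relation (3) is a conjugate of the cusp identity
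(\ref{cusprel}). We recover $V$ as $M/\ker m$.

Conversely, take an object of $\cA(C)$. The group $\Phi$ fixes $K=\ker m$
pointwise, and $R$ annihilates $V=M/K$ by relation (2). Relation (3) shows that
$e_im$ maps $M$ onto $M_i$. It also shows that $K\cap M_i=0$, since for $v$ in
this intersection we have $-v=e_imz_iv=e_imv=0$. So $M_i$ maps isomorphically onto
$(x_i-1)V$, compatibly with the $m_{ij}$. The images of the $M_i$ span $V$, so $V$
has no coinvariants. If the class of $v\in M$ is invariant, then
$e_imv\in K\cap M_i=0$ for all $i$, so $v\in K$. Thus $V$ has no invariants, and
the two constructions are inverse.

Finally, $(x_i-1)V$ is the space of vanishing cycles of $\IC(V)$ at the $i$th
point of $\ell\cap C$. Constant sheaves have no vanishing cycles, so we may compute
it from $\Rad F$, where $F\in\cP_\Lambda(X)$ corresponds to $V$. By proper base
change it is the Morse group of $F$ at the point of tangency of the $i$th cubic.
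\end{proof}

\subsection{The stalks}

\begin{proof}[Proof of Theorem \ref{stalk}]
We use the notation of \S\ref{stalksec}, and let $\pi\colon B\times\C\to B$ be
the projection. By (E1), $\cE_p$ is the direct limit of the categories
$\bP_D(B\times\C)$ as $B$ shrinks. We compute this category for a small $B$.

No nonzero covector in $T^*_D(B\times\C)$ is pulled back from $B$, and objects
of $\cP_D$ are locally constant for large $|t|$. So $R\pi_!F$ has constant
cohomology sheaves for every $F\in\cP_D(B\times\C)$. Define $F'$ by the triangle
\[F'\longrightarrow F\longrightarrow\pi^!R\pi_!F\longrightarrow F'[1].\]
Then $R\pi_!F'=0$. Since $R\pi_!$ has perverse amplitude $[0,1]$, the complex $F'$
lies in perverse degrees $0$ and $1$, and ${}^pH^1F'$ is constant. If
${}^pH^1F'$ were nonzero, then ${}^pH^2R\pi_!F'$ would be nonzero. So $F'$ is
perverse. The functor $F\mapsto F'$ is exact and kills constant sheaves, and
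$F'\to F$ is an isomorphism modulo constant sheaves. Therefore
$\bP_D(B\times\C)$ is equivalent to $\cT(B)$, where for $U\subset B$ open we put
\[\cT(U)=\{F\in\cP_D(U\times\C)\mid R\pi_!F=0\}.\]

A perverse sheaf on $\C$ with $d$ singular points is given by its stalk $V$ at a
distant base point $t_0$, together with spaces of vanishing cycles $M_i$ and maps
$V\to M_i\to V$ whose composite is $x_i-1$. Its compactly supported cohomology is
computed by the complex $\bigoplus M_i\to V$, in degrees $0$ and $1$. This
vanishes exactly when the data form a Picard--Lefschetz system. Changing the system
of paths from $t_0$ changes the data by the braid action of \S\ref{stalksec}.

Over $B^\circ=B\setminus\Sigma$ the stack $\cT$ is locally constant. An object of
$\cT(B^\circ)$ is thus a Picard--Lefschetz system together with compatible
isomorphisms to its transforms under $\pi_1(B^\circ)$. On $V$ these isomorphisms
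are the monodromy along $B^\circ\times\{t_0\}$. It follows that the systems fixed by
$\Gamma$ form the full subcategory of objects of $\cT(B^\circ)$ which are constant
along $B^\circ\times\{t_0\}$.

No nonzero object of $\cP_D(B\times\C)$ is supported on $\Sigma\times\C$. So every
object is an intermediate extension from $B^\circ\times\C$, and
$\cT(B)\to\cT(B^\circ)$ is fully faithful. Its image lies in the subcategory just
described. It remains to show that the intermediate extension $F$ of an object of
this subcategory belongs to $\cP_D$; then $R\pi_!F$ is constant, and hence zero.

The monodromy around each component of $\Sigma\times\C$ is trivial, as we see along
$t=t_0$. So $F$ is a local system outside $D$. Next let $c$ be a general point of
a component of $D\cap(\Sigma\times\C)$. After cutting by a normal slice we may
assume that $B$ is a disk. The Morse group at $c$ is then the space of vanishing
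cycles for $\pi$. If $j$ is the inclusion of the complement of $c$, then $F$ embeds
in ${}^pH^0Rj_*j^*F$. The vanishing cycles of $Rj_*j^*F$ at $c$ are
$R\Gamma_c(\Delta,F_b)$, where $F_b$ is the perverse restriction of $F$ to a nearby
fiber and $\Delta$ is a small open disk near $c$ in that fiber. (This is dual to the
fact that, for a complex with zero stalk at $c$, the vanishing and nearby cycles at
$c$ agree.) So the Morse group of $F$ embeds in
\[H^0_c(\Delta,F_b)=\ker\Bigl(\bigoplus_{i\in\Delta}M_i\to V\Bigr),\]
where the sum is over the points of $D$ in $\Delta$, with paths chosen through
$\Delta$. This kernel is zero, since $V$ is the direct sum of all the $M_i$.

Thus $F$ belongs to $\cP_D$ outside a subset $Y\subset\Sigma\times\C$ of
codimension at least three in $B\times\C$. As $L$ is finite over $D$, Lemma
\ref{purity} applies to $Y$, and $F\in\cP_D(B\times\C)$.
\end{proof}

\begin{rem}
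By Proposition \ref{Edepth} and (E2), an object of $\cE$ given on the strata of
codimension zero and one extends to $L$ if and only if it extends at one point of
each connected stratum of codimension two. By Theorem \ref{stalk}, this means that
near each such point it is the restriction of a Picard--Lefschetz system fixed by
$\Gamma$. For general singularities this condition takes the place of the
commuting squares of \cite{B}.
\end{rem}

\subsection{Proof of the extension theorems}

\begin{proof}[Proof of Theorem \ref{hartogs}]
By Proposition \ref{Edepth}, $\cE$ has depth $\dim L\ge3$.

For (a), choose relatively compact Stein neighborhoods $U_i$ of $K$, with
$\overline{U}_{i+1}\subset U_i$ and $\bigcap U_i=K$. Each $U_i$ has bounded
embedding dimension, so it is a closed analytic subset of an affine space. By
Proposition \ref{morse}, $\cE(\overline U_i)\to\cE(\partial U_i)$ is an
equivalence. By (\ref{mv}), so is $\cE(L)\to\cE(L\setminus U_i)$. The inverse limit
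of the categories $\cE(L\setminus U_i)$ is $\cE(L\setminus K)$.

For (b), let $L=Y_n\supset Y_{n-1}\supset\dots\supset Y_2=Y$ be successive generic
hyperplane sections, with $\dim Y_i=i$. The restriction of $\cE$ to $Y_i$ has depth
$i$, and $Y_i\setminus Y_{i-1}$ is affine. By Proposition \ref{morse},
$\cE(Y_i)\to\cE(Y_{i-1})$ is an equivalence for each $i\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperplane}]
We check that the constructible stack $\cP_\Lambda$ on $X$ has depth three. No
nonzero object is supported, even locally, on a stratum of dimension at most two.
So objects are intermediate extensions across such a stratum, and removing it is
fully faithful. Removing a point is an equivalence, by Lemma \ref{purity} applied
to intermediate extensions.

By Proposition \ref{morse}, $\cP_\Lambda(X)$ is equivalent to the category of germs
along $Y$. Since $Y$ is transverse to the strata, the stratification of $X$ is
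locally homeomorphic to the product of that of $Y$ with a disk, and restriction to
$Y$ preserves Morse groups. So restriction from the pullback of the stack
$\cP_\Lambda$ to the stack $\cP_{\Lambda_Y}$ is an equivalence on stalks, and hence
on global sections.
\end{proof}

\end{document}
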